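\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\N{\mathbb{N}}
\def\O{\mathcal{O}}
\def\M{\mathcal{M}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\Re{\operatorname{Re}}

\begin{document}

\title[Generic regularity of the free boundary for $s>\frac12$]{Generic regularity of free boundaries in the fractional obstacle problem with $s>\frac12$, in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study degenerate free boundary points in the obstacle problem for $(-\Delta)^s$ in the regime $s>\frac12$. We prove that, for a generic smooth obstacle near any superharmonic one, there are no such points and the whole free boundary is $C^\infty$. This is the analogue of Schaeffer's conjecture. We obtain it in every dimension $n\geq2$, while it was known for $n\leq 3$.

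The proof compares two solutions at their singular points. It rests on a weighted positivity inequality for Riesz potentials of densities that concentrate near a hyperplane.

As a consequence, for the same obstacles, the entire free boundary of the parabolic problem is $C^{2,\alpha}$ after a finite time.
\end{abstract}

\maketitle

\section{Introduction}

Given $s\in(0,1)$ and a smooth obstacle $\varphi$, the fractional obstacle problem asks for a function $u$ with
\begin{equation}\label{eq:elliptic}
\min\{(-\Delta)^su,\ u-\varphi\}=0\quad\text{in }\R^n,\qquad u(x)\to0\quad\text{as }|x|\to\infty.
\end{equation}
Its evolutionary version, which appears in optimal stopping for jump processes, is
\begin{equation}\label{eq:parabolic}
\min\{\partial_tu+(-\Delta)^su,\ u-\varphi\}=0\quad\text{in }\R^n\times(0,\infty),\qquad u(\cdot,0)=\varphi.
\end{equation}

By the work of Silvestre \cite{S07} and of Caffarelli, Salsa and Silvestre \cite{CSS08}, solutions of \eqref{eq:elliptic} are $C^{1,s}$. Each point $x_0$ of the free boundary $\partial\{u>\varphi\}$ falls into one of two classes, according to the growth for small $r$:
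\[
\begin{array}{lll}
\text{(i)}& cr^{1+s}\leq\sup_{B_r(x_0)}(u-\varphi)\leq Cr^{1+s},\quad c>0,&\text{(regular points)}\\[3pt]
\text{(ii)}& \sup_{B_r(x_0)}(u-\varphi)\leq Cr^{2}.&\text{(degenerate points)}
\end{array}
\]
Around regular points the free boundary is a $C^\infty$ hypersurface \cite{JN17,KRS19,AR20}. For \eqref{eq:parabolic} with $s>\frac12$ there is a similar alternative \cite{BFR18b,FRS23}, and Kukuljan \cite{K22} proved that the free boundary is $C^{2,\alpha}$ around regular points.

None of these smoothness results applies at degenerate points, and the set of degenerate points can be as large as the set of regular ones \cite{FR21}. What one hopes for is that they are exceptional:
\[
\textit{For a generic obstacle, is every free boundary point regular?}
\]
For the classical obstacle problem with $\Delta\varphi<0$ this is a conjecture of Schaeffer \cite{Sch74}. It was proved by Monneau \cite{M03} for $n=2$, by Figalli, Ros-Oton and Serra \cite{FRS20} for $n\leq4$, and recently by Kim \cite{K26} for $n=5$. For \eqref{eq:elliptic} it was proved by Fern\'andez-Real and Ros-Oton \cite{FR21} for $n=1$, and by Carducci and Colombo \cite{CC24} for $n\leq3$; see also \cite{FT23} for the thin obstacle problem. These proofs weigh the dimension of the degenerate set against the rate at which the free boundary leaves it in a monotone family of solutions, and this limits the dimension. For $s>\frac12$ and $n\geq4$ we know of no positive answer, even for concave obstacles.

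In this paper we work in the regime $s>\frac12$ and remove the restriction on the dimension. We impose the superharmonicity condition of Schaeffer's conjecture, which for \eqref{eq:elliptic} was first used, in its strict form, in \cite{BFR18a}. Obstacles range over the open set
\[
\O=\Big\{\varphi\in C^\infty(\overline{B_4}):\ \varphi<0\text{ in }\overline{B_4}\setminus B_1,\ \ \max\varphi>0\Big\},
\]
and are extended by non-positive values to the rest of $\R^n$. This is only a normalization, because the solution of \eqref{eq:elliptic} depends only on the positive part of $\varphi$. The word \emph{generic} is meant both in the sense of Baire category and in the sense of measure; see Definition~\ref{def:generic}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and $s\in(\frac12,1)$. Let $\varphi_0\in\O$ satisfy
\[
\Delta\varphi_0\leq0\quad\text{in }\{\varphi_0>0\}.
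\]

Then, for a generic obstacle $\varphi$ in a neighbourhood of $\varphi_0$, all free boundary points of \eqref{eq:elliptic} are regular. In particular, the free boundary is a compact $C^\infty$ hypersurface.
\end{theorem}

We deduce it from a statement that needs no sign condition. At each degenerate point $x_0$ there is a quadratic form $p\geq0$ with
\[
(u-\varphi)(x_0+x)=p(x)+o(|x|^2),
\]
see Lemma~\ref{lem:expansion}. We call $x_0$ a \emph{quadratic point} if $p\not\equiv0$.

\begin{theorem}\label{thm:quadratic}
Let $n\geq2$ and $s\in(\frac12,1)$. Then a generic obstacle $\varphi\in\O$ has no quadratic points, and all its free boundary points in $\{\Delta\varphi\leq0\}$ are regular.

Moreover, let $\varphi_a$ be any family of perturbations as in Definition~\ref{def:generic}. For almost every $a$, there are at most countably many pairs $(x,\lambda)\in\R^n\times\R$ such that $\varphi_a-\lambda\in\O$ and $x$ is a quadratic point for this obstacle.
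\end{theorem}

For $s>\frac12$ hypersurfaces have positive capacity. The contact set near a quadratic point has density zero, but it need not disappear when one linearizes. Instead one meets the very thin obstacle problem of \cite{FJ21}. Thus the difference of two nearby solutions does not solve a fixed linear equation, and its behaviour may change from scale to scale.

We therefore do not linearize. Translate two solutions so that each has a quadratic point at the origin. Let $U$ be the difference of the two functions $u-\varphi$, and let $\nu$ be the difference of the two functions $(-\Delta)^su$. Then $U\nu\leq0$, which is the inequality behind Monneau-type formulas \cite{M03,BFR18a,GR19}. We integrate it against the weight
\[
|x|^{-n-2}+A,\qquad A\gg1.
\]
The resulting quadratic form in $\nu$ is indefinite. We show that it is coercive when $\nu$ is supported, near the origin, in a thin cone around a hyperplane. The reason is that on a hyperplane the Riesz kernel is the fundamental solution of an operator of order $2s-1<1$. It follows that having a quadratic point at a given place imposes $n+1$ Lipschitz conditions on the obstacle. The place has only $n$ coordinates, so one condition is left over.

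Weighted positivity of $(-\Delta)^s$, with the fundamental solution as weight, goes back to Eilertsen \cite{E00}, following Maz'ya. The use of the Mellin transform for such inequalities is classical \cite{H77}. The special role of orders below one is also visible in the frequency gaps of \cite{CC24}.

Theorem~\ref{thm:main} has the following consequence for the parabolic problem.

\begin{corollary}\label{cor:parabolic}
Let $\varphi$ be one of the generic obstacles of Theorem~\ref{thm:main}, extended to a function in $C_c^\infty(\R^n)$ that is non-positive outside $B_4$. Then there is $T_0$ such that all free boundary points of \eqref{eq:parabolic} with $t>T_0$ are regular.

Hence, by \cite[Theorem 1.1]{K22}, the entire free boundary is of parabolic H\"older class $C_p^{2+\alpha}$ for $t>T_0$, for some $\alpha>0$.
\end{corollary}

\begin{remark}\label{rem:limits}
Three things are not proved here. First, we do not exclude degenerate points with $p\equiv0$. They can only occur where $\Delta\varphi>0$, and our inequality does not cover them (see Remark~\ref{rem:cone}). Second, in low dimensions \cite{FR21,CC24} obtain regularity for \emph{every} obstacle $\varphi-\lambda$ outside a null set of $\lambda$, whereas we perturb in more than one direction. Third, Corollary~\ref{cor:parabolic} says nothing about times before $T_0$.
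\end{remark}

\subsection{Organisation of the paper}
Section~\ref{sec:notation} fixes the notation and recalls what we use about \eqref{eq:elliptic}. In Section~\ref{sec:degenerate} we describe degenerate points and compare two solutions. Section~\ref{sec:generic} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:quadratic} and of Corollary~\ref{cor:parabolic}. The weighted inequality is proved in Section~\ref{sec:weighted}, which does not depend on Sections~\ref{sec:degenerate} and~\ref{sec:generic}. The computations with the Gamma function are in the appendix.

\section{Notation and preliminary definitions}\label{sec:notation}

Throughout, $n\geq2$, $s\in(\frac12,1)$ and $L=(-\Delta)^s$. The kernel of $L$ is $K(y)=c_{n,s}|y|^{-n-2s}$, and its fundamental solution is $\Phi(x)=\kappa|x|^{2s-n}$ with $\kappa=\kappa(n,s)>0$. Note that
\begin{equation}\label{eq:DeltaPhi}
\Delta\Phi(x)=\kappa(n-2s)(2-2s)|x|^{2s-n-2}>0\qquad\text{for }x\neq0.
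\end{equation}
Since $2s>1$, the gradient $\nabla\Phi$ is locally integrable. So $\Phi*\nu\in C^1(\R^n)$ for every bounded $\nu$ with compact support. We write $W_\nu$ for $\Phi*\nu$ minus its affine Taylor polynomial at the origin, that is
\begin{equation}\label{eq:W}
W_\nu(x)=\int k(x,z)\nu(z)\,dz,\qquad k(x,z)=\Phi(x-z)-\Phi(z)+x\cdot\nabla\Phi(z).
\end{equation}
For $e\in\S^{n-1}$ and $\varepsilon>0$ we set $\C_\varepsilon(e)=\{x:|x\cdot e|\leq\varepsilon|x|\}$.

We extend each $\varphi\in\O$ to a function in $C_c^\infty(\R^n)$ that is non-positive outside $B_4$. Let $u_\varphi$ be the solution of \eqref{eq:elliptic}, and put
\[
v_\varphi=u_\varphi-\varphi,\qquad\mu_\varphi=Lu_\varphi,\qquad\Lambda_\varphi=\{v_\varphi=0\}.
\]
Besides the alternative (i)--(ii) and the smoothness near regular points, we use the following facts from \cite{S07,CSS08}. The function $u_\varphi$ belongs to $C^{1,s}(\R^n)$. The function $\mu_\varphi$ is continuous and non-negative, it vanishes outside $\Lambda_\varphi$, and $u_\varphi=\Phi*\mu_\varphi$. In particular $u_\varphi>0$, so that $\Lambda_\varphi$ is a compact subset of $\{\varphi>0\}\subset B_1$, and $u_\varphi$ does not depend on the extension. Finally, by comparison,
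\begin{equation}\label{eq:stability}
\|u_{\varphi_1}-u_{\varphi_2}\|_{L^\infty(\R^n)}\leq\|\varphi_1-\varphi_2\|_{L^\infty(B_1)}.
\end{equation}

\begin{definition}\label{def:generic}
A sequence $(\psi_j)_{j\geq1}$ in $C^\infty(\overline{B_4})$ is \emph{admissible} if it is linearly independent, its span is dense in $C^2(\overline{B_4})$, and $\sum_j\|\psi_j\|_{C^k(B_4)}<\infty$ for every $k$. Given such a sequence and $\varphi\in C^\infty(\overline{B_4})$, we write
\[
\varphi_a=\varphi+\sum_{j\geq1}a_j\psi_j,\qquad a\in[-1,1]^\N,
\]
and we give $[-1,1]^\N$ the product of the uniform probability measures.

A set $\mathcal N\subset\O$ is \emph{negligible} if it is meagre in $C^\infty(\overline{B_4})$ and the set $\{a:\varphi_a\in\mathcal N\}$ has measure zero for every $\varphi$ and every admissible sequence. A property is \emph{generic} if it holds outside a negligible set.
\end{definition}

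For instance, the monomials multiplied by rapidly decreasing constants form an admissible sequence. A generic property holds on a dense $G_\delta$ set, and it is prevalent in the sense of \cite{HSY92}.

\begin{definition}\label{def:M}
We denote by $\M$ the space of continuous functions $\nu\colon\R^n\to\R$ that have compact support in $B_2$ and satisfy $|\nu(x)|\leq C|x|^{2-2s}$ for some $C$. For $\nu\in\M$ we set
\[
\tilde\nu(\rho,\theta)=e^{(s-1)\rho}\nu(e^\rho\theta),\qquad\|\nu\|_*=\|\tilde\nu\|_{H^{-s}(\R\times\S^{n-1})}.
\]
\end{definition}

The function $\tilde\nu$ vanishes for $\rho\geq\log2$, and $|\tilde\nu|\leq Ce^{(1-s)\rho}$. Hence $\tilde\nu\in L^1\cap L^2$ and $\|\nu\|_*$ is finite. We record a duality bound. If $g\in C^1(B_3\setminus\{0\})$ satisfies $|g|+|x||\nabla g|\leq G|x|^{-n}$, then
\begin{equation}\label{eq:duality}
\Big|\int g\,\nu\,dx\Big|\leq C(n,s)\,G\,\|\nu\|_*\qquad\text{for all }\nu\in\M.
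\end{equation}
Indeed, let $\chi(\rho)$ be a cut-off equal to $1$ for $\rho\leq\log2$ and to $0$ for $\rho\geq\log\frac52$. The integral is the pairing of $\tilde\nu$ with $\chi(\rho)e^{(n+1-s)\rho}g(e^\rho\theta)$. This function and its gradient are bounded by $CGe^{(1-s)\rho}$. So its norm in $H^1(\R\times\S^{n-1})$, and hence in $H^s$, is at most $CG$.

\section{Solutions near degenerate points}\label{sec:degenerate}

The aim of this section is Proposition~\ref{prop:two}, an estimate for the difference of two obstacles that both have a quadratic point. It uses the following inequality, whose proof is given in Section~\ref{sec:weighted}.

\begin{proposition}\label{prop:weighted}
There are $\varepsilon_0>0$ and $c_0>0$, depending only on $n$ and $s$, with the following property. For every $R\in(0,1]$ there is $A=A(n,s,R)>0$ such that
\begin{equation}\label{eq:weighted}
\int\frac{W_\nu\,\nu}{|x|^{n+2}}\,dx+A\int(\Phi*\nu)\,\nu\,dx\geq c_0\|\nu\|_*^2
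\end{equation}
whenever $\nu\in\M$ vanishes in $B_R\setminus\C_{\varepsilon_0}(e)$ for some $e\in\S^{n-1}$. Both integrals converge absolutely.
\end{proposition}

\subsection{Second order expansion}
Expansions at singular points are known from monotonicity formulas \cite{BFR18a,GR19}. We give a direct proof, which also provides the bound on $\mu_\varphi$ that we need.

\begin{lemma}\label{lem:expansion}
Let $\varphi\in\O$ and let $x_0$ be a degenerate point. Then
\begin{equation}\label{eq:mubound}
0\leq\mu_\varphi(x_0+z)\leq C|z|^{2-2s}\qquad\text{for all }z\in\R^n,
\end{equation}
for some constant $C$. Moreover $v_\varphi(x_0+x)=p(x)+o(|x|^2)$, where $p\geq0$ is a quadratic form with
\begin{equation}\label{eq:Deltap}
\Delta p=\int\Delta\Phi(z)\,\mu_\varphi(x_0+z)\,dz-\Delta\varphi(x_0).
\end{equation}
In particular, $x_0$ is a quadratic point if $\Delta\varphi(x_0)\leq0$.
\end{lemma}

\begin{proof}
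We translate $x_0$ to the origin and drop the subscript $\varphi$. Since $v$ is bounded, $0\leq v\leq M|x|^2$ in $\R^n$ for some $M$.

At any $z\in\Lambda$ both $v$ and $\nabla v$ vanish, so that $\mu(z)=L\varphi(z)-\int v(y)K(y-z)\,dy$. Also $\mu(0)=0$, because $\mu$ is continuous and vanishes outside $\Lambda$. Subtracting, and using $v\geq0$, we find for $z\in\Lambda$ that
\begin{align*}
\mu(z)&=L\varphi(z)-L\varphi(0)+\int v(y)\big(K(y)-K(y-z)\big)\,dy\\
&\leq C|z|+CM\int_{|y|\leq2|z|}|y|^{2-n-2s}\,dy+CM|z|\int_{|y|>2|z|}|y|^{1-n-2s}\,dy.
\end{align*}
As $2s>1$ and $\Lambda$ is bounded, this gives \eqref{eq:mubound}.

Next let $|x|=r$, and write $\omega(z)=|z|^{2s-n-2}\mu(z)$. In \eqref{eq:W} we expand $k(x,z)$ to second order in $x$ when $|z|>2r$, and we bound its three terms separately when $|z|\leq2r$. This gives
\begin{equation}\label{eq:taylor}
W_\mu(x)=\frac12\int_{|z|>2r}x\cdot D^2\Phi(z)x\ \mu(z)\,dz+E(x),
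\end{equation}
with
\[
|E(x)|\leq Cr^2\int\min\Big\{\frac{|z|}r,\frac r{|z|}\Big\}\,\omega(z)\,dz+\int_{B_{2r}}\Phi(x-z)\mu(z)\,dz.
\]
By \eqref{eq:mubound} we have $\omega\leq C|z|^{-n}$, and so $E=O(r^2)$. Moreover
\[
W_\mu(x)=v(x)+\varphi(x)-\varphi(0)-x\cdot\nabla\varphi(0)=O(r^2).
\]
Averaging \eqref{eq:taylor} over $\partial B_r$, we see that $\int_{|z|>2r}\Delta\Phi\,\mu$ stays bounded as $r\to0$. By \eqref{eq:DeltaPhi} this means that $\omega\in L^1$.

It follows that $E=o(r^2)$. For the first term this is dominated convergence. For the second, we separate the ball $B_{\delta r}(x)$ from its complement, and get
\[
\int_{B_{2r}}\Phi(x-z)\mu(z)\,dz\leq C\delta^{2s}r^2+C\delta^{2s-n}r^2\int_{B_{2r}}\omega\qquad\text{for every }\delta\in(0,1).
\]
Thus the expansion holds with $D^2p=\int D^2\Phi\,\mu-D^2\varphi(0)$. The form $p$ is non-negative because $v$ is. Finally, the integral in \eqref{eq:Deltap} is positive, since $\mu\not\equiv0$.
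\end{proof}

\subsection{Comparison of two solutions}
We sort the quadratic points into countably many closed families.

\begin{definition}
For $e\in\S^{n-1}$ and $m\in\N$, let $Z(e,m)$ be the set of pairs $(x,\varphi)\in\overline{B_1}\times\O$ such that $x\in\Lambda_\varphi$, $\|\varphi\|_{C^3(B_4)}\leq m$, and
\[
\mu_\varphi(x+y)\leq m|y|^{2-2s}\ \text{ for }y\in\R^n,\qquad\mu_\varphi(x+y)=0\ \text{ for }y\in B_{1/m}\setminus\C_{\varepsilon_0}(e).
\]
\end{definition}

\begin{lemma}\label{lem:Z}
Each $Z(e,m)$ is closed in $\overline{B_1}\times\O$. Let $\mathcal E$ be a countable dense subset of $\S^{n-1}$. If $x$ is a quadratic point for $\varphi\in\O$, then $(x,\varphi)\in Z(e,m)$ for some $e\in\mathcal E$ and $m\in\N$.
\end{lemma}

\begin{proof}
If $\varphi_j\to\varphi$, then $u_{\varphi_j}\to u_\varphi$ uniformly by \eqref{eq:stability}. Hence $\mu_{\varphi_j}\to\mu_\varphi$ as distributions. Since $\mu_\varphi$ is continuous, all the conditions pass to the limit.

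At a quadratic point we have $p(y)\geq c(y\cdot e')^2$ for some $c>0$ and $e'\in\S^{n-1}$. So $v_\varphi(x+y)>0$, and therefore $\mu_\varphi(x+y)=0$, for all small $y\notin\C_{\varepsilon_0/2}(e')$. Choose $e\in\mathcal E$ with $|e-e'|\leq\varepsilon_0/2$. Then $\C_{\varepsilon_0/2}(e')\subset\C_{\varepsilon_0}(e)$, and by \eqref{eq:mubound} any large $m$ will do.
\end{proof}

Fix $m$, and let $A$ be the constant of Proposition~\ref{prop:weighted} for $R=1/m$. For $x\in\overline{B_1}$ we define two bounded seminorms on $C^2(\overline{B_4})$:
\begin{align*}
J_x(\psi)&=|\psi(x)|+|\nabla\psi(x)|,\\
N_x(\psi)&=\Big\|\big(1+A|y|^{n+2}\big)\psi(x+y)-\psi(x)-y\cdot\nabla\psi(x)\Big\|_{C^2_y(B_3)}.
\end{align*}

\begin{proposition}\label{prop:two}
Let $(x_1,\varphi_1)$ and $(x_2,\varphi_2)$ belong to $Z(e,m)$. Then
\[
J_{x_1}(\varphi_1-\varphi_2)\leq C_1N_{x_1}(\varphi_1-\varphi_2)+C_2|x_1-x_2|.
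\]
The constants $C_1$ and $C_2$ depend only on $n$, $s$ and $m$.
\end{proposition}

\begin{proof}
Write $v_i(y)=v_{\varphi_i}(x_i+y)$ and $\mu_i(y)=\mu_{\varphi_i}(x_i+y)$. For $y\in\overline{B_3}$ set
\[
U=v_1-v_2,\qquad\nu=\mu_1-\mu_2,\qquad\psi(y)=\varphi_1(x_1+y)-\varphi_2(x_2+y).
\]
Then $\nu\in\M$, it vanishes in $B_{1/m}\setminus\C_{\varepsilon_0}(e)$, and $U=\Phi*\nu-\psi$.

Each $v_i$ has a minimum, equal to zero, at the origin. So $U(0)=0$ and $\nabla U(0)=0$. Hence $\Phi*\nu$ and $\psi$ have the same affine Taylor polynomial $P$ at the origin, and
\[
W_\nu=U+\psi-P,\qquad\Phi*\nu=U+\psi.
\]
Furthermore $v_i\mu_i=0$, so that
\[
U\nu=-v_1\mu_2-v_2\mu_1\leq0.
\]
Inserting these three relations in \eqref{eq:weighted}, we obtain
\[
c_0\|\nu\|_*^2\leq\int\frac{g\,\nu}{|y|^{n+2}}\,dy,\qquad g=\big(1+A|y|^{n+2}\big)\psi-P.
\]
Since $g(0)=0$ and $\nabla g(0)=0$, we may apply \eqref{eq:duality} to $|y|^{-n-2}g$, with $G=C\|g\|_{C^2(B_3)}$. Therefore
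\[
\|\nu\|_*\leq C\|g\|_{C^2(B_3)}.
\]

On the other hand, $\psi(0)=\int\Phi\,\nu$ and $\nabla\psi(0)=-\int\nabla\Phi\,\nu$. Because $2s>1$, the bound \eqref{eq:duality} applies to $\Phi$ and to $\nabla\Phi$ as well. Thus
\begin{equation}\label{eq:jets}
|\psi(0)|+|\nabla\psi(0)|\leq C\|\nu\|_*\leq C\|g\|_{C^2(B_3)}.
\end{equation}
To finish, note that $\psi$ differs from $(\varphi_1-\varphi_2)(x_1+\cdot)$ by $\varphi_2(x_1+\cdot)-\varphi_2(x_2+\cdot)$. The norm of this function in $C^2(B_3)$ is at most $Cm|x_1-x_2|$. So \eqref{eq:jets} gives the claim.
\end{proof}

\section{Regularity of the free boundary for generic obstacles}\label{sec:generic}

\subsection{The stationary problem}
The seminorm $N_x$ has a kernel of dimension $n+1$, on which $J_x$ is a norm. This turns Proposition~\ref{prop:two} into the statement that $Z(e,m)$ lies locally on a Lipschitz graph of codimension $n+1$.

\begin{proposition}\label{prop:graph}
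Fix $e$, $m$ and a dense linear subspace $Y$ of $C^2(\overline{B_4})$. Then $\overline{B_1}$ is covered by finitely many closed balls $D$, each of which comes with a subspace $V\subset Y$ of dimension $n+1$ and a constant $C$, such that the following holds.

Let $(x_1,\varphi_1),(x_2,\varphi_2)\in Z(e,m)$ with $x_1,x_2\in D$. Suppose that $\varphi_1-\varphi_2=\psi+\psi'$ with $\psi\in V$. Then
\begin{equation}\label{eq:graph}
\|\psi\|_{C^2(B_4)}\leq C\big(|x_1-x_2|+\|\psi'\|_{C^2(B_4)}\big).
\end{equation}
\end{proposition}

\begin{proof}
Fix $z\in\overline{B_1}$. Let $V_0\subset C^2(\overline{B_4})$ be the space of functions
\[
x\mapsto\frac{b+q\cdot(x-z)}{1+A|x-z|^{n+2}},\qquad(b,q)\in\R\times\R^n.
\]
For such a function $N_z=0$ and $J_z=|b|+|q|$. So the function
\[
(x,\psi)\mapsto J_x(\psi)-C_1N_x(\psi),
\]
which is continuous on $\overline{B_1}\times C^2(\overline{B_4})$, is positive at $x=z$ on the unit sphere of $V_0$. Let $V$ be spanned by $n+1$ elements of $Y$ that are close enough to a basis of $V_0$. Let $D$ be a small enough closed ball centred at $z$. By compactness there is $c>0$ with
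\[
J_x(\psi)-C_1N_x(\psi)\geq c\|\psi\|_{C^2(B_4)}\qquad\text{for }\psi\in V,\ x\in D\cap\overline{B_1}.
\]
Now \eqref{eq:graph} follows from Proposition~\ref{prop:two} and the triangle inequality for $J_{x_1}$ and $N_{x_1}$. The interiors of finitely many such balls cover $\overline{B_1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
Let $\mathcal N$ be the union, over $e\in\mathcal E$ and $m\in\N$, of the projections of $Z(e,m)$ to $\O$. By Lemma~\ref{lem:Z}, an obstacle outside $\mathcal N$ has no quadratic points. By Lemma~\ref{lem:expansion} it then has no degenerate points in $\{\Delta\varphi\leq0\}$. So for the first statement we need to show that $\mathcal N$ is negligible.

Fix an admissible sequence and let $Y$ be its span. Fix $e$ and $m$, and a ball $D$ with its space $V$ from Proposition~\ref{prop:graph}. Set
\[
\mathcal N'=\{\varphi\in\O:\ (x,\varphi)\in Z(e,m)\text{ for some }x\in D\}.
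\]
This set is closed in $\O$, because $D$ is compact, and $\mathcal N$ is a countable union of such sets.

Let $\varphi\in C^\infty(\overline{B_4})$ be arbitrary. By \eqref{eq:graph} with $\psi'=0$, the set
\[
\{\psi\in V:\ \varphi+\psi\in\mathcal N'\}
\]
is the image of a subset of $D\subset\R^n$ under a Lipschitz map. Since $\dim V=n+1$, it has measure zero in $V$. In particular $\mathcal N'$ has empty interior, and so $\mathcal N$ is meagre.

Next choose $k$ such that $V\subset Y_k=\operatorname{span}(\psi_1,\dots,\psi_k)$, and write $Y_k=V\oplus V'$. By Fubini's theorem along $V$, for every fixed $(a_j)_{j>k}$ the set of $(a_1,\dots,a_k)$ with $\varphi_a\in\mathcal N'$ is null. A second use of Fubini's theorem shows that $\{a:\varphi_a\in\mathcal N'\}$ is null. Hence $\mathcal N$ is negligible.

We turn to the second statement. It suffices to prove that, for almost every $a$, the set
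\[
S_a=\{(x,\lambda)\in D\times\R:\ (x,\varphi_a-\lambda)\in Z(e,m)\}
\]
is finite. The triples $(a,x,\lambda)$ with $(x,\lambda)\in S_a$ form a $\sigma$-compact set, with $\lambda$ bounded. So the set of $a$ for which $S_a$ is infinite is Borel, and we may again fix $(a_j)_{j>k}$.

Write $\sum_{j\leq k}a_j\psi_j=\psi+\psi'$ with $\psi\in V$ and $\psi'\in V'$. By \eqref{eq:graph}, on the set of these triples $\psi$ is a Lipschitz function of $(x,\psi',\lambda)$. The latter ranges over a bounded subset of a space of dimension
\[
n+(k-n-1)+1=k.
\]
Thus $(x,\psi',\lambda)\mapsto\psi+\psi'$ is a Lipschitz map from a bounded subset of $\R^k$ to $Y_k\cong\R^k$, and its fibres correspond to the sets $S_a$. By the area formula, almost every fibre is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varphi\in\O$ with $\|\varphi-\varphi_0\|_{C^2(B_4)}\leq\delta$. Since $u_{\varphi_0}>0$, the bound \eqref{eq:stability} gives $u_\varphi\geq c$ in $\overline{B_2}$ for small $\delta$, where $c>0$ does not depend on $\varphi$ or $\delta$. On $\Lambda_\varphi$ we then have $\varphi_0\geq c-\delta>0$, and hence $\Delta\varphi\leq n\delta$.

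Since $\Lambda_\varphi\subset B_1$, we also have $c\leq u_\varphi(2e_1)\leq\Phi(e_1)\int\mu_\varphi$. So at every degenerate point, by \eqref{eq:Deltap},
\[
\Delta p\geq\Delta\Phi(2e_1)\,\frac{c}{\Phi(e_1)}-n\delta.
\]
This is positive if $\delta$ is small. Thus, in this neighbourhood of $\varphi_0$, every degenerate point is quadratic. By Theorem~\ref{thm:quadratic} a generic obstacle has none. The smoothness of the free boundary then follows from \cite{JN17,KRS19}.
\end{proof}

\subsection{The parabolic problem}
Let $Q_r=B_r\times(-r^{2s},r^{2s})$. We use the following known results about the solution $u$ of \eqref{eq:parabolic}, with $\varphi\in C_c^\infty(\R^n)$.

\begin{enumerate}
\item[(a)] The function $u$ is Lipschitz and $C^1$ for $t>0$. It satisfies $\partial_tu\geq0$ and $D^2_{x,t}u\geq-C$, with $C$ depending only on $\varphi$, $n$ and $s$; see \cite{CF13,BFR18b}.
\item[(b)] If a free boundary point $X_0$ is not regular, then $\sup_{X_0+Q_r}(u-\varphi)\leq C_\varepsilon r^{2-\varepsilon}$ for every $\varepsilon>0$; see \cite[Corollary 1.4]{FRS23}.
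\item[(c)] For every $c>0$ there is $\eta>0$ with the following property \cite[Theorem 1.1]{FRS23}. Let $v$ be Lipschitz, with $(0,0)\in\partial\{v>0\}$ and $\sup_{Q_1}v\geq c$. Suppose that in $Q_{1/\eta}$
\[
\min\{(\partial_t+L)v-f,v\}=0,\quad\partial_tv\geq0,\quad D^2_{x,t}v\geq-\eta,\quad|\nabla f|+|\partial_tf|\leq\eta,
\]
and that $R|\nabla v|+R^{2s}|\partial_tv|\leq R^{1+s}$ in $Q_R\cap\{|t|<1/\eta\}$ for all $R\geq1$. Then in $Q_{1/2}$ the free boundary is a $C^{1,\tau}$ graph in a space direction, for some $\tau>0$.
\end{enumerate}

\begin{proof}[Proof of Corollary~\ref{cor:parabolic}]
\emph{Step 1: convergence.} By comparison $\varphi\leq u\leq u_\varphi$. As $t\to\infty$, the function $u(\cdot,t)$ increases to a solution of \eqref{eq:elliptic}, that is, to $u_\varphi$. The convergence is uniform in $\R^n$, by Dini's theorem and the decay of $u_\varphi$. Since $u$ is semiconvex and $u_\varphi\in C^{1,s}$, we also get that $\nabla u\to\nabla u_\varphi$ and $\partial_tu\to0$ uniformly.

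For large $t$ we have $u>0$ on the support of $\varphi$, and so $u\geq0$ everywhere. As $(\partial_t+L)u\geq0$, the function $u$ is strictly positive at all later times. Hence for large $t$ the free boundary lies in $\overline{B_1}$.

\emph{Step 2: the free boundary is a graph.} Suppose that $(x_k,t_k)$ are non-regular free boundary points with $t_k\to\infty$ and $x_k\to x_0$. Then $x_0\in\Lambda_\varphi$. It is not an interior point of $\Lambda_\varphi$, because $u=\varphi$ on $\Lambda_\varphi$ at all times. So $x_0$ is a free boundary point of \eqref{eq:elliptic}, and it is regular by Theorem~\ref{thm:main}. Put $v=u-\varphi$ and
\[
v_k(x,t)=\frac{v(x_k+rx,\,t_k+r^{2s}t)}{Mr^{1+s}},\qquad M=2\big(1+[\nabla v_\varphi]_{C^s(\R^n)}\big).
\]
For $r<1$ we have $D^2_{x,t}v_k\geq-Cr^{1-s}$. The right-hand side $f$ of the equation for $v_k$ is independent of $t$, and $|\nabla f|\leq Cr^s$. For fixed small $r$ and large $k$, Step~1 gives the growth condition in (c). It also gives $\sup_{Q_1}v_k\geq c$, with $c>0$ independent of $r$, because $x_0$ is regular. So (c) applies if we first take $r$ small and then $k$ large.

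Fix such a $k$, and move $(x_k,t_k)$ to the origin. After a rotation in space, there are a small bounded $C^{1,\tau}$ domain $G$, with $0\in\partial G$ and inner normal $e_n$ there, and constants $b,\rho>0$, such that
\[
\mathcal G=\{(x,t):\ x+bte_n\in G,\ -\rho<t\leq0\}\subset\{v>0\}.
\]

\emph{Step 3: the point is regular.} The function $w=\partial_tu\geq0$ is continuous, and it solves $(\partial_t+L)w=0$ in $\{v>0\}$. If $w(\cdot,0)\equiv0$, then $u(\cdot,0)=u_\varphi$, and (i) contradicts (b).

Otherwise $w\geq c_1>0$ in $B\times[-\rho,0]$, for some ball $B$ and after reducing $\rho$. Shrinking $G$ and $\rho$, we may assume that this cylinder is at positive distance from $\mathcal G$. Then $\bar w=w-c_1\mathbf 1_B$ is non-negative for $-\rho\leq t\leq0$, and $(\partial_t+L)\bar w\geq c_2>0$ in $\mathcal G$.

Fix $\beta\in(s,1)$. Let $d$ be a regularized distance to $\R^n\setminus G$. By \cite[Section 2]{RS17} we have $Ld^\beta\leq-cd^{\beta-2s}+C$ in $G$. Since $2s>1$, this dominates $|\nabla d^\beta|\leq Cd^{\beta-1}$. Hence
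\[
h(x,t)=(t+\rho)\,d^\beta(x+bte_n)\qquad\text{satisfies}\qquad(\partial_t+L)h\leq C\quad\text{in }\mathcal G.
\]
By comparison $w\geq c_3h$ in $\mathcal G$, for some $c_3>0$. Therefore, for small $r$,
\[
v(re_n,0)\geq\int_{-r/(2b)}^0w(re_n,t)\,dt\geq c\,r^{1+\beta}.
\]
Since $1+\beta<2$, this contradicts (b).
\end{proof}

\section{The weighted inequality}\label{sec:weighted}

In this section we prove Proposition~\ref{prop:weighted}. We first diagonalize the bilinear form
\[
\B(\nu,\nu')=\int\frac{W_\nu\,\nu'}{|x|^{n+2}}\,dx,\qquad\nu,\nu'\in\M.
\]
Then we show that it is positive on a hyperplane, and that the positivity persists in a thin cone.

Set $\alpha=\frac n2-s>0$. For $\xi\in\R$ write $\zeta=1+s+i\xi$, and define
\begin{equation}\label{eq:h}
h_\xi(\omega)=\int_0^\infty\Big[(1-2r\omega+r^2)^{-\alpha}-1-2\alpha r\omega\Big]\,r^{-\zeta-1}\,dr,\qquad\omega\in[-1,1].
\end{equation}
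The bracket is $O(r^2)$ at zero and $O(r)$ at infinity, and $1<\Re\zeta<2$. So the integral converges, except possibly for $\omega=1$. For $\sigma\in\{s,s-\frac12\}$ and integers $\ell\geq0$, let
\begin{equation}\label{eq:M}
M^\sigma_\ell(\xi)=\frac{\Gamma\big(\frac{\ell-\zeta}2\big)\,\Gamma\big(\frac{\ell+\zeta}2+\alpha\big)}{\Gamma\big(\frac{\ell-\zeta}2+\sigma\big)\,\Gamma\big(\frac{\ell+\zeta}2+\alpha+\sigma\big)}.
\end{equation}
By Lemma~\ref{lem:eigen}, up to positive constants, the numbers $M_\ell^s(\xi)$ are the eigenvalues of the kernel $h_\xi(\theta\cdot\theta')$ on $\S^{n-1}$. The numbers $M_\ell^{s-1/2}(\xi)$ are the eigenvalues of the \emph{same} kernel on the equator
\[
\Sigma=\{\theta\in\S^{n-1}:\theta_n=0\}.
\]
No argument in \eqref{eq:M} meets a pole of $\Gamma$, so $M_\ell^\sigma$ is continuous in $\xi$. We have $\Gamma(w+\sigma)/\Gamma(w)\sim w^\sigma$ as $|w|\to\infty$ with $\Re w\geq-1$, by Stirling's formula. Hence
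\begin{equation}\label{eq:stirling}
(1+\ell^2+\xi^2)^\sigma M^\sigma_\ell(\xi)\to4^\sigma\qquad\text{as }\ell+|\xi|\to\infty.
\end{equation}

For a complex-valued $F\in H^{-s}(\S^{n-1})$, let $F_\ell$ be its component in the spherical harmonics of degree $\ell$. We set
\[
\|F\|_\xi^2=\sum_\ell(1+\ell^2+\xi^2)^{-s}\|F_\ell\|_{L^2}^2,\qquad q_\xi(F)=\sum_\ell\Re M^s_\ell(\xi)\,\|F_\ell\|^2_{L^2}.
\]
By \eqref{eq:stirling}, $q_\xi$ is a bounded form on $H^{-s}(\S^{n-1})$.

\begin{lemma}\label{lem:diagonal}
Let $\nu,\nu'\in\M$, and let $F(\xi)=\int_\R\tilde\nu(\rho,\cdot)e^{-i\xi\rho}\,d\rho$. Then $\B(\nu,\nu')$ converges absolutely, $\|\nu\|_*^2$ is comparable to $\int\|F(\xi)\|_\xi^2\,d\xi$, and
\[
|\B(\nu,\nu')|\leq C\|\nu\|_*\|\nu'\|_*,\qquad\B(\nu,\nu)=c\int_\R q_\xi(F(\xi))\,d\xi.
\]
The constants $C$ and $c>0$ depend only on $n$ and $s$.
\end{lemma}

\begin{proof}
The comparability is the description of $H^{-s}(\R\times\S^{n-1})$ by the spectrum of the Laplacian. Let $\tilde W(\rho,\theta)=e^{-(1+s)\rho}W_\nu(e^\rho\theta)$. In the variables $(\rho,\theta)$ we have
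\[
\B(\nu,\nu')=\iint\tilde W\,\tilde\nu'\,d\rho\,d\theta.
\]
The kernel $k$ in \eqref{eq:W} is homogeneous of degree $-2\alpha$, and $\nu(z)\,dz=e^{(1+s+2\alpha)\rho'}\tilde\nu\,d\rho'd\theta'$. Therefore
\[
\tilde W(\rho,\theta)=\iint e^{-(1+s)(\rho-\rho')}\,k\big(e^{\rho-\rho'}\theta,\theta'\big)\,\tilde\nu(\rho',\theta')\,d\rho'd\theta'.
\]
Here $k(r\theta,\theta')$ is $\kappa$ times the bracket in \eqref{eq:h}, with $\omega=\theta\cdot\theta'$. So this kernel is integrable in $(\rho,\theta)$ and in $(\rho',\theta')$, uniformly in the other pair. In particular $\tilde W\in L^2$, which gives the absolute convergence. The Fourier transform of the kernel in $\rho-\rho'$ is $\kappa h_\xi(\theta\cdot\theta')$.

Let $F'$ be the Fourier transform of $\tilde\nu'$. By Plancherel's theorem and Lemma~\ref{lem:eigen},
\[
\B(\nu,\nu')=c\int_\R\sum_\ell M^s_\ell(\xi)\,\big\langle F_\ell(\xi),F'_\ell(\xi)\big\rangle_{L^2}\,d\xi.
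\]
The bound now follows from \eqref{eq:stirling}. For $\nu'=\nu$ we take real parts.
\end{proof}

\begin{remark}\label{rem:cone}
We have $M_1^s(0)<0$, because $\Gamma(-\frac s2)<0$ and the other three factors are positive. So $\B$ is indefinite. It is also invariant under dilations, up to a positive factor. Hence \eqref{eq:weighted} fails for every $A$ if no condition is put on the support of $\nu$.
\end{remark}

\begin{lemma}\label{lem:equator}
Let $\xi\in\R$, and let $F\in H^{-s}(\S^{n-1})$ be non-zero and supported in $\Sigma$. Then $q_\xi(F)>0$.
\end{lemma}

\begin{proof}
Let $\sigma=s-\frac12$. Since $\frac12<s<1$, the trace map $H^s(\S^{n-1})\to H^\sigma(\Sigma)$ is bounded and onto. Its kernel is the closure of $C_c^\infty(\S^{n-1}\setminus\Sigma)$; see \cite[Chapter 1]{LM72}. By duality $F=G\,\delta_\Sigma$ for some non-zero $G\in H^{-\sigma}(\Sigma)$, and the map $G\mapsto G\,\delta_\Sigma$ is bounded. Here $\delta_\Sigma$ is the surface measure of $\Sigma$, which for $n=2$ is the counting measure on two points.

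We claim that, for some $c>0$,
\begin{equation}\label{eq:reduction}
q_\xi(G\,\delta_\Sigma)=c\sum_j\Re M^\sigma_j(\xi)\,\|G_j\|^2_{L^2(\Sigma)},
\end{equation}
where $G_j$ are the components of $G$ in the spherical harmonics of $\Sigma$. This proves the lemma, because all the coefficients are positive by Lemma~\ref{lem:positive}.

By \eqref{eq:stirling}, both sides of \eqref{eq:reduction} are continuous on $H^{-\sigma}(\Sigma)$. So we may assume that $G$ is smooth. Set
\[
H(\theta)=\int_\Sigma\Re h_\xi(\theta\cdot\theta')\,G(\theta')\,d\theta',\qquad\theta\in\S^{n-1}.
\]
If $n=2$, then $2\alpha<1$ and $h_\xi$ is continuous on $[-1,1]$. If $n\geq3$, then
\[
|h_\xi(\theta\cdot\theta')|\leq C|\theta-\theta'|^{1-2\alpha}=C|\theta-\theta'|^{-(n-2)+2\sigma},
\]
which is uniformly integrable on $\Sigma$. In both cases $H$ is continuous on $\S^{n-1}$.

By Lemma~\ref{lem:eigen} on $\S^{n-1}$, the components of $H$ are $H_\ell=c'\Re M_\ell^s(\xi)F_\ell$ with $c'>0$. The Poisson integrals $\sum_\ell r^\ell H_\ell$ converge uniformly to $H$ as $r\uparrow1$. Hence
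\[
c'q_\xi(F)=\lim_{r\uparrow1}\sum_\ell r^\ell\langle H_\ell,F_\ell\rangle=\int_\Sigma H\,\overline G=\int_\Sigma\int_\Sigma\Re h_\xi(\theta\cdot\theta')\,G(\theta')\overline{G(\theta)}\,d\theta'd\theta.
\]
Lemma~\ref{lem:eigen} on $\Sigma$ now gives \eqref{eq:reduction}.
\end{proof}

\begin{lemma}\label{lem:band}
There are $\varepsilon_0>0$ and $c>0$, depending only on $n$ and $s$, such that
\[
q_\xi(F)\geq c\|F\|_\xi^2
\]
for every $\xi\in\R$ and every $F\in H^{-s}(\S^{n-1})$ supported in $\{|\theta_n|\leq\varepsilon_0\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:stirling} there is $\ell_0$ such that
\begin{equation}\label{eq:high}
\Re M_\ell^s(\xi)\geq(1+\ell^2+\xi^2)^{-s}\qquad\text{whenever }\ell+|\xi|\geq\ell_0.
\end{equation}
Suppose that the lemma is false. Then there are $\xi_j\in\R$ and $F^j$, supported in $\{|\theta_n|\leq1/j\}$, with
\[
\|F^j\|_{\xi_j}=1,\qquad q_{\xi_j}(F^j)<1/j.
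\]
By \eqref{eq:high} we have $|\xi_j|<\ell_0$. Along a subsequence, $\xi_j\to\xi$ and $F^j\rightharpoonup F$ weakly in $H^{-s}(\S^{n-1})$. The limit $F$ is supported in $\Sigma$, and $F^j_\ell\to F_\ell$ in $L^2$ for each $\ell$.

The finitely many terms of $q_{\xi_j}(F^j)$ with $\ell<\ell_0$ converge. The others are non-negative, so Fatou's lemma gives $q_\xi(F)\leq0$. By Lemma~\ref{lem:equator}, $F=0$. But then the terms with $\ell<\ell_0$ tend to zero, both in $q_{\xi_j}(F^j)$ and in $\|F^j\|^2_{\xi_j}$. Now \eqref{eq:high} gives $q_{\xi_j}(F^j)\geq1-o(1)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weighted}]
After a rotation, $e=e_n$. Take $\chi\in C_c^\infty(B_R)$ with $\chi=1$ in $B_{R/2}$, and split
\[
\nu=\nu_1+\nu_2,\qquad\nu_1=\chi\nu.
\]
The function $\nu_1$ is supported in $\C_{\varepsilon_0}(e_n)$. So the Fourier transform of $\tilde\nu_1$ is supported in $\{|\theta_n|\leq\varepsilon_0\}$, for every $\xi$. Lemmas~\ref{lem:diagonal} and~\ref{lem:band} give $\B(\nu_1,\nu_1)\geq c\|\nu_1\|_*^2$. Using the boundedness of $\B$ and Young's inequality, we find
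\[
\B(\nu,\nu)\geq c\|\nu_1\|_*^2-C\|\nu_1\|_*\|\nu_2\|_*-C\|\nu_2\|_*^2\geq c_0\|\nu\|_*^2-C\|\nu_2\|_*^2,
\]
with $c_0>0$ and $C$ depending only on $n$ and $s$.

The function $\nu_2=(1-\chi)\nu$ is supported in the compact annulus $\overline{B_2}\setminus B_{R/2}$. On compactly supported functions, smooth changes of variables and smooth multipliers are bounded in $H^{-s}$. Hence
\[
\|\nu_2\|_*^2\leq C_R\|\nu\|^2_{H^{-s}(\R^n)}\leq C_R\int|\hat\nu(\xi)|^2|\xi|^{-2s}\,d\xi=C_R'\int(\Phi*\nu)\,\nu\,dx.
\]
So \eqref{eq:weighted} holds with $A=CC_R'$.
\end{proof}

\appendix
\section{Technical tools and lemmas}

We keep the notation \eqref{eq:h} and \eqref{eq:M}. On $\S^0$, the spherical harmonics of degree $0$ and $1$ are the even and the odd functions.

\begin{lemma}\label{lem:eigen}
Let $(N,\sigma)$ be either $(n,s)$ or $(n-1,s-\frac12)$. Then there is $c_{N,\sigma}>0$ such that
\[
\int_{\S^{N-1}}h_\xi(\theta\cdot\theta')\,Y(\theta')\,d\theta'=c_{N,\sigma}\,M^\sigma_\ell(\xi)\,Y(\theta)
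\]
for every $\xi\in\R$ and every spherical harmonic $Y$ of degree $\ell$ on $\S^{N-1}$. The same identity holds with $\Re h_\xi$ and $\Re M_\ell^\sigma$ in place of $h_\xi$ and $M_\ell^\sigma$.
\end{lemma}

\begin{proof}
In both cases $2\alpha=N-2\sigma$. In this proof we let $\zeta$ vary in the complex plane. Fix $\theta\in\S^{N-1}$ and put
\[
g(r)=\int_{\S^{N-1}}(1-2r\,\theta\cdot\theta'+r^2)^{-\alpha}\,Y(\theta')\,d\theta'.
\]
For $-2\alpha<\Re\zeta<0$, the substitution $z=\theta'/r$ gives
\[
\int_0^\infty g(r)\,r^{-\zeta-1}\,dr=\int_{\R^N}|\theta-z|^{2\sigma-N}\,|z|^{\zeta-2\sigma}\,Y(z/|z|)\,dz.
\]
This is the Riesz potential of a homogeneous function. For $0<\Re b<N$, the Fourier transform of $|z|^{b-N}Y(z/|z|)$ is
\[
i^{-\ell}\pi^{\frac N2-b}\,\frac{\Gamma(\frac{\ell+b}2)}{\Gamma(\frac{\ell+N-b}2)}\,|\eta|^{-b}\,Y(\eta/|\eta|),
\]
see \cite[Chapter IV, Section 4]{SW71}. We apply this with $b=\zeta+2\alpha$, multiply by $|\eta|^{-2\sigma}$, and invert with $b=\zeta+N$. The result is $c_{N,\sigma}Y(\theta)$ times the right-hand side of \eqref{eq:M}.

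Now write $g(r)=g_0+g_1r+O(r^2)$ near zero. The function
\[
\int_0^1(g-g_0-g_1r)\,r^{-\zeta-1}\,dr+\int_1^\infty g\,r^{-\zeta-1}\,dr-\frac{g_0}\zeta-\frac{g_1}{\zeta-1}
\]
is meromorphic in $-2\alpha<\Re\zeta<2$. For $\Re\zeta<0$ it equals $\int_0^\infty g\,r^{-\zeta-1}\,dr$. For $\Re\zeta>1$ it equals $\int_0^\infty(g-g_0-g_1r)\,r^{-\zeta-1}\,dr$. At $\zeta=1+s+i\xi$ the latter is the left-hand side of the statement, so the identity follows by analytic continuation. For the last assertion, take $Y$ real and pass to real parts.
\end{proof}

\begin{lemma}\label{lem:positive}
Let $\sigma=s-\frac12$. Then $\Re M_\ell^\sigma(\xi)>0$ for all $\ell\geq0$ and $\xi\in\R$.
\end{lemma}

\begin{proof}
Replacing $\xi$ by $-\xi$ conjugates $M_\ell^\sigma$, so we may assume that $b=-\xi/2\geq0$. By Gauss's product formula,
\[
R(w):=\frac{\Gamma(w+\sigma)}{\Gamma(w)}=\lim_{k\to\infty}k^\sigma\prod_{j=0}^k\frac{w+j}{w+j+\sigma}.
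\]
In this notation,
\[
\frac1{M_\ell^\sigma(\xi)}=R(a_1+ib)\,\overline{R(a_2+ib)},\qquad a_1=\frac{\ell-1-s}2,\quad a_2=\frac{\ell+1+s}2+\alpha.
\]
For $a\in\R$ let $E_a=\bigcup_{j\geq0}[a+j,a+j+\sigma]$. We claim that
\begin{equation}\label{eq:disjoint}
E_a\cap(-E_a)=\emptyset\qquad\text{for }a=a_1\text{ and }a=a_2.
\end{equation}
This is clear when $a>0$, which covers $a_2$, and also $a_1$ for $\ell\geq2$. For $\ell\in\{0,1\}$, the intervals that form $E_{a_1}$ have length $\sigma<\frac12$. Their centres lie in
\[
a_1+\frac\sigma2+\mathbb Z=\frac\ell2-\frac34+\mathbb Z.
\]
So $E_{a_1}$ is contained in $(0,\frac12)+\mathbb Z$ if $\ell=0$, and in $(-\frac12,0)+\mathbb Z$ if $\ell=1$. This proves \eqref{eq:disjoint}.

Suppose first that $b=0$. By \eqref{eq:disjoint} we have $0\notin E_a$, so every factor of the product is positive. Thus $R(a_1)$ and $R(a_2)$ are positive.

Now let $b>0$. The product formula shows that an argument of $R(a+ib)$ is
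\[
\vartheta(a)=\int_{E_a}\frac{b}{y^2+b^2}\,dy.
\]
The integrand is even and has total mass $\pi$. By \eqref{eq:disjoint}, the closed sets $E_a$ and $-E_a$ are disjoint and leave out a neighbourhood of the origin. Hence $0<\vartheta(a)<\frac\pi2$. So $1/M_\ell^\sigma(\xi)$ has the argument $\vartheta(a_1)-\vartheta(a_2)\in(-\frac\pi2,\frac\pi2)$, and the lemma follows.
\end{proof}

\begin{thebibliography}{BFR18b}

\bibitem[AR20]{AR20} N. Abatangelo, X. Ros-Oton, \textit{Obstacle problems for integro-differential operators: higher regularity of free boundaries}, Adv. Math. \textbf{360} (2020), 106931.

\bibitem[BFR18a]{BFR18a} B. Barrios, A. Figalli, X. Ros-Oton, \textit{Global regularity for the free boundary in the obstacle problem for the fractional Laplacian}, Amer. J. Math. \textbf{140} (2018), 415--447.

\bibitem[BFR18b]{BFR18b} B. Barrios, A. Figalli, X. Ros-Oton, \textit{Free boundary regularity in the parabolic fractional obstacle problem}, Comm. Pure Appl. Math. \textbf{71} (2018), 2129--2159.

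\bibitem[CF13]{CF13} L. Caffarelli, A. Figalli, \textit{Regularity of solutions to the parabolic fractional obstacle problem}, J. Reine Angew. Math. \textbf{680} (2013), 191--233.

\bibitem[CSS08]{CSS08} L. Caffarelli, S. Salsa, L. Silvestre, \textit{Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian}, Invent. Math. \textbf{171} (2008), 425--461.

\bibitem[CC24]{CC24} M. Carducci, R. Colombo, \textit{Generic regularity of free boundaries in the obstacle problem for the fractional Laplacian}, arXiv:2412.16066.

\bibitem[E00]{E00} S. Eilertsen, \textit{On weighted positivity and the Wiener regularity of a boundary point for the fractional Laplacian}, Ark. Mat. \textbf{38} (2000), 53--75.

\bibitem[FJ21]{FJ21} X. Fern\'andez-Real, Y. Jhaveri, \textit{On the singular set in the thin obstacle problem: higher-order blow-ups and the very thin obstacle problem}, Anal. PDE \textbf{14} (2021), 1599--1669.

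\bibitem[FR21]{FR21} X. Fern\'andez-Real, X. Ros-Oton, \textit{Free boundary regularity for almost every solution to the Signorini problem}, Arch. Ration. Mech. Anal. \textbf{240} (2021), 419--466.

\bibitem[FT23]{FT23} X. Fern\'andez-Real, C. Torres-Latorre, \textit{Generic regularity of free boundaries for the thin obstacle problem}, Adv. Math. \textbf{433} (2023), 109323.

\bibitem[FRS20]{FRS20} A. Figalli, X. Ros-Oton, J. Serra, \textit{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES \textbf{132} (2020), 181--292.

\bibitem[FRS23]{FRS23} A. Figalli, X. Ros-Oton, J. Serra, \textit{Regularity theory for nonlocal obstacle problems with critical and subcritical scaling}, arXiv:2306.16008.

\bibitem[GR19]{GR19} N. Garofalo, X. Ros-Oton, \textit{Structure and regularity of the singular set in the obstacle problem for the fractional Laplacian}, Rev. Mat. Iberoam. \textbf{35} (2019), 1309--1365.

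\bibitem[H77]{H77} I. Herbst, \textit{Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$}, Comm. Math. Phys. \textbf{53} (1977), 285--294.

\bibitem[HSY92]{HSY92} B. Hunt, T. Sauer, J. Yorke, \textit{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992), 217--238.

\bibitem[JN17]{JN17} Y. Jhaveri, R. Neumayer, \textit{Higher regularity of the free boundary in the obstacle problem for the fractional Laplacian}, Adv. Math. \textbf{311} (2017), 748--795.

\bibitem[Ki26]{K26} S. Kim, \textit{Generic regularity for the classical obstacle problem in dimension five}, arXiv:2611.39276.

\bibitem[KRS19]{KRS19} H. Koch, A. R\"uland, W. Shi, \textit{Higher regularity for the fractional thin obstacle problem}, New York J. Math. \textbf{25} (2019), 745--838.

\bibitem[Ku22]{K22} T. Kukuljan, \textit{$C^{2,\alpha}$ regularity of free boundaries in parabolic non-local obstacle problems}, arXiv:2203.04055.

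\bibitem[LM72]{LM72} J.-L. Lions, E. Magenes, \textit{Non-Homogeneous Boundary Value Problems and Applications I}, Springer, 1972.

\bibitem[M03]{M03} R. Monneau, \textit{On the number of singularities for the obstacle problem in two dimensions}, J. Geom. Anal. \textbf{13} (2003), 359--389.

\bibitem[RS17]{RS17} X. Ros-Oton, J. Serra, \textit{Boundary regularity estimates for nonlocal elliptic equations in $C^1$ and $C^{1,\alpha}$ domains}, Ann. Mat. Pura Appl. \textbf{196} (2017), 1637--1668.

\bibitem[Sch74]{Sch74} D. Schaeffer, \textit{An example of generic regularity for a non-linear elliptic equation}, Arch. Rational Mech. Anal. \textbf{57} (1974), 134--141.

\bibitem[S07]{S07} L. Silvestre, \textit{Regularity of the obstacle problem for a fractional power of the Laplace operator}, Comm. Pure Appl. Math. \textbf{60} (2007), 67--112.

\bibitem[SW71]{SW71} E. Stein, G. Weiss, \textit{Introduction to Fourier Analysis on Euclidean Spaces}, Princeton University Press, 1971.

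\end{thebibliography}

\end{document}
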